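\documentclass[12pt, reqno]{amsart}
\usepackage{amsthm,amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\fl}{{\mathfrak l}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\U}{{\rm U}}
\newcommand{\I}{{\rm I}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Ext}{{\rm Ext}}
\newcommand{\Ind}{{\rm Ind}}
\newcommand{\Ber}{{\rm Ber}}
\newcommand{\sdim}{\operatorname{sdim}}
\newcommand{\hf}{{1/2}}
\newcommand{\nw}[1]{\langle #1\rangle}

\begin{document}

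\title[Bott--Borel--Weil theorem for all parabolics]
{A Bott--Borel--Weil theorem for all parabolic subgroups of the
classical and quantum general linear supergroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The cohomology of irreducible homogeneous supervector bundles is
studied for the general linear supergroup and its quantization, with
no restriction on the parabolic subgroup or on the highest weight.
We determine the composition multiplicities of every cohomology
group. For line bundles on the flag supervariety of an arbitrary
Borel subgroup, they are given by a product over the cups of a
weight diagram. For the other bundles they are finite sums of such
products. We also find exactly which irreducible bundles have no
cohomology.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be the general linear supergroup $GL(m|n)$ and $P$ a
parabolic subgroup. A finite dimensional irreducible $P$-module $E$
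defines a homogeneous supervector bundle on $G/P$, and its cohomology
groups $H^k(G/P,E)$ are $G$-modules. The same groups can be defined
for $\U_q(\mathfrak{gl}_{m|n})$ as derived functors of induction.
R.~B.~Zhang \cite{Zh} introduced them in the quantum setting and
computed them under two assumptions: $P$ contains the distinguished
Borel subgroup, and the inducing module is a dual Kac module of the
Levi factor. The cohomology is then zero, or a dual Kac module placed
in one degree. Among irreducible modules, the second assumption
admits only those which are typical for the Levi factor.

Without these assumptions the problem is unsolved already for the
classical supergroup, where it goes back to Manin (see the
introduction of \cite{Sa}). Typical and generic weights were treated
by Penkov \cite{Pe} and Coulembier \cite{Co}, and the distinguished
Borel subgroup also in \cite{Pe, San}. Serganova \cite{Se} and Gruson
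and Serganova \cite{GS} found the composition factors for dominant
weights and certain parabolic subgroups. The cohomology of the
structure sheaf was computed for a special parabolic subgroup in
\cite{GGNW}, and for super Grassmannians by Sam and Snowden
\cite{SS}. Sam \cite{Sa} extended the last result to a range of Schur
functors of tautological bundles.

In this paper we remove both assumptions, and compute the
multiplicities $[H^k(G/P,E):L]$ for all $P$, all irreducible $E$, all
$k$ and all irreducible $L$. The results are the same in the
classical and the quantum case. Theorem \ref{main} covers the line
bundles for every Borel subgroup. It expresses
$\sum_k[H^k(G/P,E):L]\,t^k$ as a product with one explicit factor for
each cup in the weight diagram of $L$. In particular, the total
multiplicity of $L$ in the cohomology of such a line bundle is zero
or a power of $2$. Theorem \ref{general} gives the multiplicities for
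an arbitrary irreducible bundle. Theorem \ref{vanishing} gives a
necessary and sufficient condition for the whole cohomology to
vanish, and a sufficient condition for it to be semisimple. In the
semisimple case the multiplicities determine the modules. In general
they determine the characters, but we do not describe the extensions
between the composition factors.

Our method is to regard derived parabolic induction as a product, and
to study words in the one dimensional modules of $GL(1|0)$, $GL(0|1)$
and $GL(1|1)$. Several ingredients are borrowed. The reflections in
rank one come from \cite{De, Pe}, and the cup diagrams from Brundan
and Stroppel \cite{BS4}. Translation functors were used for the
recursive computation of cohomology in \cite{Se, GS}, and the
splitting of complexes by parity is familiar from \cite{CPS}. The
passage to the quantum case rests on an isomorphism theorem of Geer
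\cite{Ge} and of Lehrer, Zhang and Zhang \cite{LZZ}.

Section \ref{Prelim} collects the known results that we use. Section
\ref{Functors} develops the calculus of words, and compares classical
with quantum induction. The cohomology groups are computed in Section
\ref{BBW}, first for words and then in general.

\section{Preliminaries}\label{Prelim}

Here we fix notation and state the results quoted from the
literature.

\subsection{The general linear supergroup}
Let $V$ be a complex superspace of dimension $m|n$ with an ordered
homogeneous basis. Put $s_a=1$ if the $a$-th basis vector is even,
and $s_a=-1$ if it is odd. The sequence $s$ is arbitrary, and is
called distinguished if the even vectors come first. Let $G=GL(V)$,
with Lie superalgebra $\fg$ and diagonal Cartan subalgebra $\fh$.
Cutting the basis into consecutive pieces gives a decomposition
$V=V_1\oplus\dots\oplus V_r$ and a subgroup $P$ of block lower
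triangular matrices, with Levi factor $\prod_aGL(V_a)$. Every
parabolic subgroup arises in this way. The Lie superalgebras of $P$
and of its Levi factor are $\fp$ and $\fl$. We write
$H^k(G/P,E)=R^k\Ind_P^G(E)$.

Weights $\lambda=\sum\lambda_a\epsilon_a$ are always integral. We
ignore parity changes, by requiring a vector of weight $\lambda$ to
have parity $\sum_{s_a=-1}\lambda_a$. The one dimensional module
$\Ber$ has weight $\sum s_a\epsilon_a$. The \emph{labels} of
$\lambda$ are the integers
\begin{equation}\label{labels}
 i_a=s_a\lambda_a-\sum_{b<a}s_b+\frac{1-s_a}{2}.
\end{equation}
These are the numbers $(\lambda+\rho,\epsilon_a)$ for a suitable
normalization of $\rho$.

Write an odd element of $\fg$ as a pair of matrices $(x,y)$, and let
$e_j$ be the coefficient of $u^j$ in $\det(1+uxy)$. Then \cite{BKN}
\begin{equation}\label{ring}
 H^*(G,\C)=S(\fg_{\bar1}^*)^{G_{\bar0}}
 =\C[e_1,\dots,e_{\min(m,n)}],\qquad \deg e_j=2j.
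\end{equation}
Restriction to a block diagonal subgroup $GL(m'|n')$ sends $e_j$ to
$e_j$ if $j\le\min(m',n')$, and to zero otherwise. Also, restriction
and inflation identify $H^*(P,\C)$ with the cohomology of the Levi
factor. Indeed, a central cocharacter of the Levi factor acts with
positive weights on the higher cohomology of the unipotent radical.

\subsection{Weight diagrams}
Take the highest weight of an irreducible $G$-module with respect to
the distinguished sequence. Mark an integer by $>$ if it occurs only
among the first $m$ labels, by $<$ if it occurs only among the last
$n$, by $\times$ if it occurs in both lists, and by $\circ$
otherwise. The result is the \emph{weight diagram} $\mu$ of the
module, which we denote by $L(\mu)$. The \emph{core} of $\mu$ is the
function on $\Z$ with the value $1$ at each $>$, the value $-1$ at
each $<$, and $0$ elsewhere. The positions of $>$ and $<$ are the
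\emph{core positions}.

Read the crosses as opening brackets and the circles as closing
brackets. Each cross, at a position $a$, is then matched with a
circle at some $b>a$, and $c=(a,b)$ is called a \emph{cup} of $\mu$.
Every non-core position strictly inside $c$ is an end of a smaller
cup. Let $|c|$ be the number of cups strictly inside $c$. The maximal
ones among them are the \emph{children} of $c$. Number the non-core
positions $i$ from left to right by consecutive integers $x(i)$,
fixing one such numbering for each core. Let $\ell(\mu)$ be the sum
of the $x(i)$ over the crosses of $\mu$.

Two irreducible modules have the same central character if and only
if they have the same core, so modules decompose according to cores.
If $M$ has core $\gamma$, let $F_iM$ be the summand of $M\otimes V$
with core $\gamma-\delta_i+\delta_{i+1}$, and $E_iM$ the summand of
$M\otimes V^*$ with core $\gamma+\delta_i-\delta_{i+1}$. Here
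$\delta_i$ is the characteristic function of $\{i\}$. These functors
are exact, and $M\otimes V=\bigoplus_iF_iM$.

\begin{theorem}[\cite{Br, BS4}]\label{known}
\begin{enumerate}
\item If $\mu$ has no cross, the Kac module of $\mu$ and its dual
version are both equal to $L(\mu)$.
\item Suppose that the symbols of $\mu$ at $i,i+1$ are $(>,*)$ or
$(*,<)$ with $*\in\{\times,\circ\}$. Then $F_iL(\mu)=L(\mu')$, where
$\mu'$ has these two symbols interchanged.
\item Suppose that $i$ and $i+1$ are not core positions. If $(i,i+1)$
is a cup of $\mu$, then $F_iL(\mu)=L(\mu')$, where $\mu'$ has $(<,>)$
in place of $(\times,\circ)$. Otherwise $F_iL(\mu)=0$.
\item For $\mu,\nu$ with the same core, $\Ext^k_G(L(\mu),L(\nu))=0$
unless $k\equiv\ell(\mu)-\ell(\nu)\pmod2$.
\end{enumerate}
\end{theorem}

Part (4) holds because the blocks are Koszul, and an arrow of the
quiver exchanges the two ends of a cup.

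We work in the bounded derived category of finite dimensional
modules, and allow formal shifts by half-integers. For an object $M$
put
\[
 \chi(M,\mu)=\sum_k[H^k(M):L(\mu)]\,t^k .
\]
Whenever $\mu'$ is defined by part (2) or (3) of the theorem, we have
\begin{equation}\label{transl}
 \chi(M,\mu)=\chi(F_iM,\mu').
\end{equation}
If $f=\sum f_kt^k$ has non-negative integer coefficients, $f\cdot M$
means $\bigoplus_kM[-k]^{\oplus f_k}$. An object is
\emph{semisimple} if it is a direct sum of shifts of irreducible
modules. Finally, $[h]_t=(t^h-t^{-h})/(t-t^{-1})$ and
$[h]_t!=[1]_t\cdots[h]_t$.

\subsection{The quantized universal enveloping algebra}
Let $\U_q(\fg)$ be the Drinfeld--Jimbo superalgebra over $\C(q)$
attached to the sequence $s$. Its presentation and
Poincar\'e--Birkhoff--Witt (PBW) basis are given in \cite{Ya}. Let
$\U_q(\fl)\subset\U_q(\fp)$ be the subalgebras generated by the
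Cartan elements and the Chevalley generators of $\fl$ and $\fp$
respectively.

As in \cite{Zh}, let $\cC(\fp,\fl)$ be the category of weight modules
over $\U_q(\fp)$ which are locally finite over $\U_q(\fl)$, and
define $\cC(\fg,\fl)$ and $\cC(\fg,\fg)$ similarly. The induction
functor $\I:\cC(\fp,\fl)\to\cC(\fg,\fg)$ is the right adjoint of
restriction. The Dolbeault cohomology groups of the quantum
homogeneous supervector bundle defined by $E$ are the $R^k\I(E)$.
With $\U(\fg)$ in place of $\U_q(\fg)$, this construction gives
$H^k(G/P,E)$ for finite dimensional $E$; see \cite{San, GS, Co}.

\begin{theorem}[\cite{Ge}, {\cite[\S2.4]{LZZ}}]\label{EK}
Let $\U_\hbar(\fg)$ be the $\hbar$-adic form of $\U_q(\fg)$, where
$q=e^\hbar$. For every $s$ there is an isomorphism
$\U_\hbar(\fg)\cong\U(\fg)[[\hbar]]$ of topological superalgebras
which is the identity on $\fh$.
\end{theorem}

\section{Induction Functors}\label{Functors}

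This section establishes the rules for computing with induced
modules. We work with the classical supergroup until Section
\ref{compare}.

\subsection{Words}
For objects $M$ over $GL(V_1)$ and $N$ over $GL(V_2)$ define
\[
 M\circ N=R\Ind_P^{GL(V_1\oplus V_2)}
 \bigl(M\boxtimes(N\otimes\Ber^{\sdim V_1})\bigr).
\]
This product preserves distinguished triangles in each variable. It
is associative, by transitivity of induction and the tensor identity.
Cores add under it, since induction respects central characters. We
usually omit the sign $\circ$.

\begin{definition}
For $i\in\Z$, let $X_i$ and $Y_i$ be the one dimensional modules with
label $i$ over $GL(1|0)$ and $GL(0|1)$ respectively. For
$g\in\Z+\frac12$, let $Z_g$ be the $GL(1|1)$-module $\Ber^{g-\hf}$.
A \emph{word} is a finite sequence of these letters. We use the same
symbol for a word and for the product of its letters.
\end{definition}

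If $P$ is the Borel subgroup for $s$, then $R\Ind_P^G(\C_\lambda)$ is
the word whose $a$-th letter is $X_{i_a}$ for $s_a=1$ and $Y_{i_a}$
for $s_a=-1$, with $i_a$ as in \eqref{labels}. We call it the
\emph{word of $\lambda$}.

Let $w_i$ be the subword of $w$ formed by its letters $X_i$ and
$Y_i$. Call $w$ \emph{alternating} if no $w_i$ has two equal letters
next to each other. The core positions of such a word are the $i$ for
which $w_i$ has odd length. Put
\[
 k_i=\Bigl\lfloor\frac{{\rm length}(w_i)}2\Bigr\rfloor,\qquad
 \sigma_i=\begin{cases}
 1,& w_i=(X_iY_i)^k,\ k\ge1,\\
 -1,& w_i=(Y_iX_i)^k,\ k\ge1,\\
 0,&\text{otherwise}.\end{cases}
\]
We say that there are $k_i$ \emph{pairs} at $i$. Adding or removing a
pair at $i$ means changing the length of a non-empty $w_i$ by two,
keeping its first letter. Let $z_g$ be the number of letters $Z_g$
in $w$.

List the subscripts of the letters $X$ and $Z$ in their order of
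appearance as $x_1,\dots,x_m$, and those of the letters $Y$ and $Z$
as $y_1,\dots,y_n$. Define
\begin{align*}
 d(w)={}&\#\{a<b: x_a<x_b\}+\#\{a<b: y_a>y_b\}\\
 &+\tfrac12\#\{a<b: x_a=x_b\}+\tfrac12\#\{a<b: y_a=y_b\},
\end{align*}
and set $\nw w=w[d(w)]$. Any two letters $Z$ contribute exactly $1$
to $d(w)$.

There are two symmetries. Tensoring with $\Ber$ raises all subscripts
by one. Reversing the parity of $V$ gives an equivalence $\iota$
which respects $\circ$, exchanges $X_i$ with $Y_{1-i}$, and sends
$Z_g$ to $Z_{1-g}$ and $F_i$ to $F_{-i}$. Both symmetries
preserve $d$.

\begin{lemma}\label{Leibniz}
The object $F_iw$ is an iterated extension of the words obtained by
applying to a single letter of $w$ one of the substitutions
\[
 X_i\mapsto X_{i+1},\qquad Y_{i+1}\mapsto Y_i,\qquad
 Z_{i+\hf}\mapsto X_{i+1}Y_i.
\]
The same holds for $E_iw$, with $X_{i+1}\mapsto X_i$,
$Y_i\mapsto Y_{i+1}$ and $Z_{i+\hf}\mapsto X_iY_{i+1}$.
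\end{lemma}
\begin{proof}
For one letter this is immediate. The $P$-module $V_1\oplus V_2$ has
a filtration with factors $V_1$ and $V_2$. Applying the tensor
identity and separating the cores, we find that $F_i(M\circ N)$ is an
extension of $F_iM\circ N$ and $M\circ F_iN$. The argument for $E_i$
is the same.
\end{proof}

\subsection{Relations among words}
The cohomology of line bundles on the projective line gives
\begin{equation}\label{Bott}
 X_iX_i=0=Y_iY_i,\qquad X_iX_j\cong X_jX_i[1],\quad
 Y_jY_i\cong Y_iY_j[1]\quad(i>j).
\end{equation}
The words $X_iY_j$ and $Y_jX_i$ are two dimensional
$GL(1|1)$-modules. For $i\ne j$ they are irreducible and isomorphic.
For $i=j$ there are exact sequences
\begin{equation}\label{Kac}
\begin{gathered}
 0\to Z_{i+\hf}\to X_iY_i\to Z_{i-\hf}\to0,\\
 0\to Z_{i-\hf}\to Y_iX_i\to Z_{i+\hf}\to0.
\end{gathered}
\end{equation}
Multiplying them by a letter which kills the middle term, we obtain
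\begin{equation}\label{hop}
\begin{gathered}
 X_iZ_{i-\hf}\cong X_iZ_{i+\hf}[1],\qquad
 Y_iZ_{i+\hf}\cong Y_iZ_{i-\hf}[1],\\
 Z_{i+\hf}X_i\cong Z_{i-\hf}X_i[1].
\end{gathered}
\end{equation}

\begin{lemma}\label{commute}
Interchanging two adjacent letters of $w$ does not change the
isomorphism class of $\nw w$, provided that they are not $X_i$ and
$Y_i$ with the same $i$, and are not two letters $Z$. A word which is
not alternating is zero.
\end{lemma}
\begin{proof}
By the preceding remarks and the symmetry $\iota$, the first claim
reduces to $\nw{X_iZ_g}\cong\nw{Z_gX_i}$. Each of $X_0Z_{-\hf}$ and
$Z_\hf X_0$ is the cohomology of the structure sheaf of a projective
superspace of dimension $1|1$. This sheaf is an extension of line
bundles of degrees $0$ and $-1$ on the projective line, so both words
equal $\C$. With \eqref{hop} and a twist by $\Ber$, this settles the
cases $i=g\pm\frac12$.

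By Lemma \ref{Leibniz}, for $i>g$ the functor $F_i$ replaces $X_i$ by
$X_{i+1}$ in both words. For $i<g$ the functor $E_{i-1}$ replaces it
by $X_{i-1}$. This gives all the other cases.

If $w$ is not alternating, we can make two equal letters $X_i$ or
$Y_i$ adjacent and apply \eqref{Bott}.
\end{proof}

The restriction concerning two letters $Z$ will be removed in
Corollary \ref{ss}. Until then we move only the letters $X$ and $Y$.

\begin{lemma}\label{moves}
Let $w$ be alternating.
\begin{enumerate}
\item Suppose that $w_i$ is not empty, and that $w'$ results from
replacing one $Z_{i-\hf}$ by $Z_{i+\hf}$. Then
$\nw w\cong\nw{w'}[-\sigma_i]$.
\item Suppose that $w'$ results from moving one pair from $i$ to
$i+1$, and that $w'_i$ and $w_{i+1}$ are not empty. Then
$\nw w\cong\nw{w'}[-(\sigma_i+\sigma_{i+1})/2]$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Place $w_i$ immediately before the letter in question. By
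\eqref{hop}, $w\cong w'[\eta]$, where $\eta=1$ if $w_i$ ends with
$X_i$ and $\eta=-1$ otherwise. If $w_i$ has $x$ letters $X_i$ and $y$
letters $Y_i$, then $d(w')-d(w)=x-y$. In every case
$\eta-(x-y)=-\sigma_i$.

(2) Put $Z=Z_{i+\hf}$. The sequences \eqref{Kac} give two complexes
\[
 X_iY_i\to Y_iX_i,\qquad Y_{i+1}X_{i+1}\to X_{i+1}Y_{i+1}
\]
in degrees $0,1$, and each has $H^0=H^1=Z$. Such an object is
classified by an element of $\Ext^2(Z,Z)$, which is one dimensional
by \eqref{ring}. By Frobenius reciprocity, $\Ext^*(Z,\,\cdot\,)$ has
dimension at most one on each of the four terms, whereas
$\Ext^*(Z,Z)$ is infinite dimensional. Thus neither complex splits,
and both represent the same object $J$.

Let $u=w'_i$ and $v=w_{i+1}$, and let $u^+,v^+$ be these words with
one more pair. Put $\alpha=1$ if $u$ ends with $X_i$, and $\alpha=0$
otherwise. Put $\beta=1$ if $v$ begins with $X_{i+1}$, and $\beta=0$
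otherwise. Using \eqref{Bott} and the two descriptions of $J$, we get
\[
 u^+v[-\alpha]\cong uJv\cong uv^+[-\beta].
\]
Let $x,y$ and $x',y'$ count the letters $X,Y$ of $u$ and of $v$. Then
$d(u^+v)-d(uv^+)=(y-x)/2+(x'-y')/2$, while
\[
 \alpha+\frac{y-x}2=\frac{1-\sigma_i}2,\qquad
 \beta-\frac{x'-y'}2=\frac{1+\sigma_{i+1}}2 .
\]
This proves the claim for the word $u^+v$. In general we make $u^+v$
a consecutive subword of $w$. The contribution of the remaining
letters to $d$ is the same for $w$ and $w'$.
\end{proof}

Next we apply translation functors. In the following two lemmas the
letters can be ordered so that at most one word in Lemma
\ref{Leibniz} is non-zero.

\begin{lemma}\label{swap}
Let $w$ be alternating with $z_{i+\hf}=0$. Suppose that $w_i=X_i$ and
$w_{i+1}$ has even length, or that $w_{i+1}=Y_{i+1}$ and $w_i$ has
even length. Then $F_i\nw w\cong\nw{w'}$, where $w'$ is obtained by
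interchanging the subscripts $i$ and $i+1$.
\end{lemma}
\begin{proof}
By the symmetry $\iota$ we may assume $w_i=X_i$. The case of empty
$w_{i+1}$ is clear. Otherwise put $k=k_{i+1}$ and
$\sigma=\sigma_{i+1}$. Place $X_i$ next to that end of $w_{i+1}$
which carries an $X_{i+1}$. The only substitution giving an
alternating word $w''$ is the one applied to the $Y_{i+1}$ at the
other end. We have $d(w'')=d(w)+\sigma(k-1)/2$, so
$F_i\nw w\cong\nw{w''}[-\sigma(k-1)/2]$.

The word $w''$ has one pair at $i$, with sign $\sigma$, and has $k-1$
pairs at the core position $i+1$. Moving the latter to $i$ by Lemma
\ref{moves}(2) gives $\nw{w'}\cong\nw{w''}[-\sigma(k-1)/2]$.
\end{proof}

\begin{lemma}\label{cap}
Let $w$ be alternating with $z_{i+\hf}=0$. Suppose that $w_i$ and
$w_{i+1}$ have lengths $2k$ and $2l$, where $k+l>0$. If
$\sigma_i=\sigma_{i+1}$, then $F_iw=0$. Otherwise let $\sigma$ be the
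sign of $\sigma_{i+1}-\sigma_i$. Then
\[
 F_i\nw w\cong\nw{w'}[-\sigma(k+l-1)/2]
\]
for an alternating word $w'$ which differs from $w$ only at $i$ and
$i+1$. These are core positions of $w'$, and together carry $k+l-1$
pairs.
\end{lemma}
\begin{proof}
A substitution can give an alternating word only if it is applied to
the $X_i$ at an end of $w_i$, or to the $Y_{i+1}$ at an end of
$w_{i+1}$. If $k=0$, there is just the second term. The contribution
to $d$ of the changed letter with each of the other $l-1$ letters
$Y_{i+1}$ then changes by $\sigma/2$.

If $k>0$, use the order $w_iw_{i+1}$ when $\sigma_i=1$, and
$w_{i+1}w_i$ when $\sigma_i=-1$. The second term has two successive
letters $Y_i$, and vanishes. The first has two successive letters
$X_{i+1}$ exactly when $\sigma_i=\sigma_{i+1}$. In the remaining
cases it is alternating, and the contribution to $d$ of the changed
letter with each of the other $k+l-1$ letters $X_i$, $X_{i+1}$
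changes by $\sigma/2$.
\end{proof}

\subsection{Comparison with quantum induction}\label{compare}

\begin{proposition}\label{quantum}
The finite dimensional irreducible weight modules of $\U_q(\fg)$
correspond bijectively to those of $\fg$, with equal characters, and
likewise for $\fp$. Denote the correspondence by a subscript $q$. For
every such irreducible $\fp$-module $E$, and all $k$ and $\mu$,
\[
 [R^k\I(E_q):L(\mu)_q]=[H^k(G/P,E):L(\mu)].
\]
Moreover, Theorem \ref{known}(4) holds for the modules $L(\mu)_q$.
\end{proposition}
\begin{proof}
Induction commutes with extension of scalars, and the irreducible
modules involved are absolutely irreducible. We may therefore work
over $\C((\hbar))$ on both sides. Let $\cO$ and $\cO_q$ be the
categories of finitely generated weight modules whose weights lie in
a finite union of cones $\nu+Q_+$, where $Q_+$ is the monoid spanned
by the positive roots.

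Choose finitely many weight vectors generating $M\in\cO_q$, and take
the $\C[[\hbar]]$-span of their images under monomials in the
Chevalley generators. By the triangular decomposition, each weight
space of this lattice is finitely generated, hence complete. Thus
every element of $\U_\hbar(\fg)$ of a fixed weight acts on the
lattice, and Theorem \ref{EK} makes $M$ a $\fg$-module with the same
weight spaces. Any two such lattices are commensurable, so the
construction is functorial. It can be reversed, and a weight vector
generates the same submodule for the two structures. We obtain an
equivalence $\cO_q\simeq\cO$ preserving characters. In particular
both categories are Noetherian.

Restricting this equivalence to finite dimensional modules, for $\fg$
and for the factors of $\fl$, proves the first and last assertions.
It also shows that these categories of finite dimensional modules
have enough projectives.

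The following argument applies on either side, with $\U$ the relevant
enveloping algebra. Let $Q(\mu)$ be the finite dimensional projective
cover of $L(\mu)$, and put $\Delta(N)=\U(\fg)\otimes_{\U(\fp)}N$. By
the PBW theorem, $\Delta$ is an exact functor
$\cC(\fp,\fl)\to\cC(\fg,\fl)$. Adjunction and duality give
\begin{equation}\label{Ext}
\begin{aligned}
 {}[R^k\I(E):L(\mu)]&=\dim\Ext^k_{\cC(\fp,\fl)}(Q(\mu),E)\\
 &=\dim\Ext^k_{\cC(\fg,\fl)}(\Delta(E^*),Q(\mu)^*).
\end{aligned}
\end{equation}
Grade the weights by an integral linear function which is $0$ on the
simple roots of $\fl$ and $1$ on the other simple roots. Let
$\cC_d\subset\cC(\fg,\fl)$ consist of the modules living in degrees
$\ge d$. Choose $d$ so that $\cC_d$ contains $\Delta(E^*)$ and
$Q(\mu)^*$.

Let $T$ be a finite dimensional projective $\U(\fl)$-module, let
$N=\U(\fp)\otimes_{\U(\fl)}T$, and let $N'\subset N$ be the part of
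degree $<d$. The modules $\Delta(N/N')$ are projective generators of
$\cC_d\cap\cO$. The module $\Delta(N)$ is projective in
$\cC(\fg,\fl)$. Also $N'$ has a projective resolution in
$\cC(\fp,\fl)$ living in degrees $<d$, so $\Ext^*(\Delta(N'),M)=0$
for $M\in\cC_d$. It follows that
$\Ext^{>0}_{\cC(\fg,\fl)}(\Delta(N/N'),M)=0$. Hence the last group in
\eqref{Ext} can be computed in $\cC_d\cap\cO$.

A module of $\cO$ is locally $\fl$-finite if and only if its graded
pieces are finite dimensional. Thus the equivalence preserves
$\cC_d\cap\cO$. It preserves $Q(\mu)^*$, which is the finite
dimensional injective hull of $L(\mu)^*$. It preserves lowest weight
Verma modules, by their universal property. Finally it preserves
$\Delta(E^*)$, which is the quotient of such a Verma module by the
submodule generated by the part of its radical lying in the degree of
the lowest weight. So \eqref{Ext} has the same value on the two
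sides.
\end{proof}

\section{Bott--Borel--Weil Theorem}\label{BBW}

The main results are Theorems \ref{main}, \ref{general} and
\ref{vanishing}. We prove them for the classical supergroup.
Proposition \ref{quantum} then gives them for the Dolbeault
cohomology groups of $\U_q(\fg)$.

\subsection{The product attached to a cup diagram}
Let $w$ be an alternating word and $\mu$ a weight diagram. We assume
that they are \emph{compatible}, meaning that they belong to the same
$GL(m|n)$ and have the same core. The number of cups of $\mu$ is then
$\sum_ik_i+\sum_gz_g$.

\begin{definition}\label{Pi}
For a cup $c=(a,b)$ of $\mu$ put
\[
 h_c=\sum_{a<i<b}k_i+\sum_{a<g<b}z_g-|c|.
\]
Starting with the innermost cups, define
\[
 j_c=k_a+k_b+\sum_ik_i+\sum_{c'}\max(j_{c'}-1,0),
\]
where $c'$ runs over the children of $c$, and $i$ over the core
positions inside $c$ but inside no child. Set
\[
 f_c=\begin{cases}
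 [h_c]_t,& j_c=0,\\[2pt]
 \sum_\sigma t^{\,\sigma(h_c+(k_a+k_b-1)/2)},& j_c>0,
 \end{cases}
\]
where the sum is over the signs $\sigma=\pm1$ such that
$\sigma_a\in\{0,-\sigma\}$ and $\sigma_b\in\{0,\sigma\}$. Finally let
$\Pi(w,\mu)=\prod_cf_c$.
\end{definition}

\begin{lemma}\label{support}
We have $\Pi(w,\mu)\ne0$ if and only if every cup $c=(a,b)$ satisfies
$h_c+k_a+k_b\ge1$ and $\sigma_a\sigma_b\ne1$. In that case
$h_c+k_a+k_b=1$ for the outermost cups, and the subscript of every
letter $Z$ lies inside a cup.
\end{lemma}
\begin{proof}
Put $u_c=h_c+k_a+k_b$. This number is the sum of the $u_{c'}-1$ over
the children, plus the number of pairs and letters $Z$ in $[a,b]$
which lie in the closed interval of no child. Hence $0\le j_c\le u_c$
if $u_{c'}\ge1$ for all cups $c'$ inside $c$. An innermost cup with
$u_c\le0$ therefore has $j_c=h_c=0$, and so $f_c=0$. The first
assertion now follows from the definition of $f_c$.

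The closed interval of an outermost cup contains $u_c+|c|$ pairs and
letters $Z$. Their total number in $w$ equals the number of cups,
which gives the second assertion.
\end{proof}

\subsection{The computation of cohomology groups}
Our first aim is the identity
\begin{equation}\label{goal}
 \chi(\nw w,\mu)=\Pi(w,\mu)
\end{equation}
for compatible $w$ and $\mu$. Call an alternating word \emph{plain}
if all its $k_i$ are zero.

Suppose that $\mu$ has no cups. By Lemma \ref{commute}, we can order
$w$ as a decreasing sequence of letters $X$ followed by an increasing
sequence of letters $Y$. This is the word of a dominant weight for
the distinguished Borel subgroup, so it is a dual Kac module. Thus
\eqref{goal} follows from Theorem \ref{known}(1). We proceed by
induction on the number of cups.

\begin{lemma}\label{reduce}
Assume \eqref{goal} for diagrams with fewer than $N$ cups, where
$N\ge1$. To prove it for diagrams with $N$ cups, it suffices to treat
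the case where $\mu$ has a cup $c=(a,b)$ such that $w_a,w_b$ are
empty and one of the following holds:
\begin{itemize}
\item[(A)] $b=a+1$;
\item[(B)] $b=a+2$ and $k_{a+1}\ge1$.
\end{itemize}
The same reduction is valid within the class of plain words, where
only {\rm(A)} occurs.
\end{lemma}
\begin{proof}
Choose a cup $c=(a,b)$ with $|c|=0$, so that all positions strictly
inside it are core positions. Each of the following operations
multiplies the two sides of \eqref{goal} by the same power of $t$.
None of them changes $j_c$ or the factor of any other cup.

(i) Move a letter $Z$ across a core position inside $c$, or a pair
between adjacent core positions inside $c$. Both sides are unchanged,
by Lemma \ref{moves}.

(ii) Suppose that $w_b$ is not empty, and put $\sigma=\sigma_b$. Move
a letter $Z$ out of $c$ across $b$, or move a pair from a core
position $b-1$ to $b$. The number $h_c+(k_a+k_b-1)/2$ drops by $1$ or
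by $1/2$, so $f_c$ is multiplied by $t^{-\sigma}$ or $t^{-\sigma/2}$.
Lemma \ref{moves} gives the same factor on the left. The
corresponding operations at $a$ work with $\sigma=-\sigma_a$.

(iii) If $b-1$ is a core position and $k_{b-1}=z_{b-\hf}=0$,
interchange the positions $b-1$ and $b$ in both $w$ and $\mu$. Both
sides are unchanged, by Lemma \ref{swap} and \eqref{transl}. Here
$F_{b-1}$ is applied to the old word if the core symbol is $>$, and
to the new word if it is $<$.

Suppose that $b>a+1$ and that we are not in case (B). Then any pairs
at $b-1$ can be moved to $b-2$ or to $b$, and any letters $Z_{b-\hf}$
can be moved across $b-1$. Operation (iii) now shortens $c$.
Repeating this, we reach case (B) or $b=a+1$. Plain words remain
plain throughout.

It remains to treat $b=a+1$ when $w_a,w_b$ are not both empty. By
(ii) we may assume $z_{a+\hf}=0$, so that $h_c=0$ and $j_c=k_a+k_b$.
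If $\sigma_a=\sigma_b$, both sides of \eqref{goal} vanish by Lemma
\ref{cap} and \eqref{transl}. Otherwise these give
$\chi(\nw w,\mu)=f_c\,\chi(\nw{w'},\mu')$. The diagram $\mu'$ has
lost the cup $c$, and its two new core positions carry $j_c-1$ pairs
of $w'$. The numbers $h$ and $j$ of all other cups are therefore
unchanged. So $\Pi(w,\mu)=f_c\,\Pi(w',\mu')$, and the induction
hypothesis applies.
\end{proof}

\subsubsection{A special case: plain words}

\begin{proposition}\label{plain}
If $w$ is plain, then \eqref{goal} holds and $w$ is semisimple.
\end{proposition}
\begin{proof}
For a plain word all $j_c$ vanish, and $\Pi(w,\mu)=\prod_c[h_c]_t$.
All exponents in this product have the same parity.

Consider case (A) of Lemma \ref{reduce}, and put $z=z_{a+\hf}=h_c$.
If $z=0$, then $F_aw=0$ and $f_c=0$. Otherwise $F_aw$ is an iterated
extension of plain words $w^{(1)},\dots,w^{(z)}$, where $w^{(r)}$ has
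$X_{a+1}Y_a$ in place of the $r$-th letter $Z_{a+\hf}$. We have
$d(w^{(r)})=d(w)+2r-z-1$. Thus $F_a\nw w$ is an iterated extension of
the objects $\nw{w^{(r)}}[z+1-2r]$.

By induction, all the $\chi(\nw{w^{(r)}},\mu')$ equal
$\prod_{c'\ne c}f_{c'}$. Hence $L(\mu')$ occurs in the cohomology of
the $z$ shifted objects in degrees of one parity only, and no
cancellation takes place in the long exact sequences. Summing over
$r$ produces the factor $[z]_t=f_c$, and proves \eqref{goal}.

Now let $\Pi(w,\mu)\ne0$. For a half-integer $g$, let $x(g)$ be the
value of $x$ at the nearest non-core position to its left. Take an
outermost cup with left end $a_0$. A point $g$ inside it lies in a
number of cups congruent to $x(g)-x(a_0)+1$ modulo $2$. A cup in it
with left end $a$ lies strictly inside a number of cups congruent to
$x(a)-x(a_0)$. By Lemma \ref{support}, the outermost cup contains as
many letters $Z$ as cups, itself included. Adding up, we find
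\[
 \sum_c(h_c-1)\equiv\sum_gz_g\,x(g)-\ell(\mu)\pmod2 .
\]
So $k+\ell(\mu)$ has the same parity for all $k$ and all composition
factors $L(\mu)$ of $H^k(w)$. The object $w$ is an iterated extension
of the corresponding $L(\mu)[-k]$. By Theorem \ref{known}(4), there
are no non-zero morphisms of degree one between these. Thus all the
extensions split.
\end{proof}

Given a core, a half-integer $g$ and $N\ge0$, there is a unique
diagram with that core and with $N$ cups, all containing $g$. We call
it the \emph{rainbow} around $g$.

\begin{corollary}\label{ss}
\begin{enumerate}
\item $Z_gZ_{g'}\cong Z_{g'}Z_g$. Hence $\nw w$ depends only on the
subwords $w_i$ and the numbers $z_g$.
\item If $w$ is plain and its letters $Z$ are $N$ copies of $Z_g$,
then $\nw w\cong[N]_t!\cdot L(\varrho)$, where $\varrho$ is the
compatible rainbow around $g$.
\item For $z\ge1$,
$F_a\nw{Z_{a+\hf}^z}\cong[z]_t\cdot\nw{X_{a+1}Y_aZ_{a+\hf}^{z-1}}$.
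\end{enumerate}
\end{corollary}
\begin{proof}
A semisimple object is determined by the polynomials $\chi$, which
gives (1). In (2), Lemma \ref{support} forces every cup to contain
$g$, and then $h_c=N-|c|$. Part (3) follows from (2) and Theorem
\ref{known}(3).
\end{proof}

\subsubsection{Arbitrary words and line bundles}
In case (B) two terms appear whose degrees differ by an odd number,
so parity cannot separate them. We use the cohomology ring instead.

\begin{lemma}\label{key}
Let $k\ge1$, $z\ge0$ and $N=k+z$. Put
\[
 u=X_0(Y_0X_0)^kZ_{-\hf}^z,\qquad
 u'=X_1Y_{-1}X_0(Y_0X_0)^{k-1}Z_{-\hf}^z .
\]
Then $F_{-1}F_0\nw u\cong(t^{N-\hf}+t^{-N+\hf})\cdot\nw{u'}$.
\end{lemma}
\begin{proof}
Let $G=GL(N+1|N)$. Put $W_{k,z}=X_0(Y_0X_0)^k\circ\Ber^{-1}$, where
the last factor is a module over $GL(z|z)$. Then
$W_{k,z}=R\Ind_P^G(\C)$ for a parabolic subgroup $P$ whose Levi
factor is the product of $GL(z|z)$ and a torus. By Corollary
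\ref{ss}(2),
\begin{equation}\label{uW}
\begin{aligned}
 \nw u&\cong[z]_t!\cdot W_{k,z}[(N^2-z^2)/2],\\
 \nw{u'}&\cong[z]_t!\cdot X_1Y_{-1}W_{k-1,z}[((N-1)^2-z^2)/2].
\end{aligned}
\end{equation}

Let $K_j$ be the Koszul object of $e_j$, that is, the cone of
$e_j:\C[-2j]\to\C$. We claim that
\begin{equation}\label{Koszul}
 W_{k,z}\cong K:=K_{z+1}\otimes\dots\otimes K_N
 \qquad\text{for all }k\ge0.
\end{equation}
By \eqref{Kac} and Lemma \ref{moves}(1), the word $u$ is an iterated
extension of shifts of $X_0Z_{-\hf}^N$. The rainbow belonging to this
word is the diagram of the trivial module. Thus the cohomology of
$W_{k,z}$ has only trivial composition factors. The same is clearly
true of $K$.

For $j>z$ the class $e_j$ restricts to zero on $P$, so the canonical
map $\C\to K_j$ has a retraction over $P$. The tensor product of
these retractions corresponds, by adjunction, to a morphism
$K\to W_{k,z}$. Apply $\Ext^*_G(\C,\,\cdot\,)$ to it. Since the $e_j$
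form a regular sequence, we get an $H^*(G,\C)$-linear map
\[
 H^*(G,\C)/(e_{z+1},\dots,e_N)\longrightarrow
 H^*(P,\C)=\C[e_1,\dots,e_z]
\]
sending $1$ to $1$. This map is bijective. Hence the cone $C$ of
$K\to W_{k,z}$ satisfies $\Ext^*_G(\C,C)=0$. If $C$ were non-zero,
its lowest cohomology group would have a trivial submodule, which is
a contradiction. This proves \eqref{Koszul}.

Let $L=F_{-1}F_0\C$. It is a summand of $V\otimes V$, and by Theorem
\ref{known} it is irreducible. Its diagram has $<,>,>$ at $-1,0,1$,
surrounded by $N-1$ nested cups. As $W_{k,z}$ has only trivial
composition factors, $F_{-1}F_0W_{k,z}\cong W_{k,z}\otimes L$.

Let $G'=GL(N|N-1)$. Corollary \ref{ss}(2), applied to
$X_0Z_{-\hf}^{N-1}$ and to $X_1Y_{-1}X_0Z_{-\hf}^{N-1}$, shows that
$L\cong X_1Y_{-1}\circ\C_{G'}$. Thus $L$ is induced from a character
of a parabolic subgroup $P'$ with Levi factor
$GL(1|0)\times GL(0|1)\times G'$. The restriction of $e_j$ to $P'$ is
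inflated from $G'$, and is zero for $j=N$. By \eqref{Koszul} for $G$
and for $G'$, the restriction of $W_{k,z}$ to $P'$ is therefore the
inflation of $(1+t^{2N-1})\cdot W_{k-1,z}$. The tensor identity now
gives
\[
 W_{k,z}\otimes L\cong(1+t^{2N-1})\cdot X_1Y_{-1}W_{k-1,z}.
\]
Comparison with \eqref{uW} finishes the proof.
\end{proof}

\begin{theorem}\label{main}
Let $w$ be any word and $\mu$ any weight diagram. If $w$ is
alternating and compatible with $\mu$, then
\begin{equation}\label{formula}
 \chi(w,\mu)=t^{d(w)}\prod_{c\text{ a cup of }\mu}f_c,
\end{equation}
with $f_c$ as in Definition \ref{Pi}. Otherwise $\chi(w,\mu)=0$.

In particular, let $B$ be any Borel subgroup, $\lambda$ any weight
and $w$ the word of $\lambda$. Then this formula gives
$\sum_k[H^k(G/B,\C_\lambda):L(\mu)]\,t^k$, for both the classical and
the quantum supergroup.
\end{theorem}
\begin{proof}
The vanishing follows from Lemma \ref{commute} and the decomposition
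by cores. It remains to prove \eqref{goal} in the two cases of Lemma
\ref{reduce}. By Corollary \ref{ss}(1), we may assume that the
letters with subscripts inside $c$ form a consecutive subword. The
translation functors used below kill all the other letters, and the
replacements made do not change the contribution of those letters
to $d$.

In case (A) we have $j_c=0$ and $f_c=[z]_t$, where $z=z_{a+\hf}$. If
$z=0$, both sides vanish. Otherwise Corollary \ref{ss}(3) gives
$F_a\nw w\cong f_c\cdot\nw{w'}$, where $w'$ has $X_{a+1}Y_a$ in place
of one $Z_{a+\hf}$.

In case (B) we have $j_c=k_{a+1}\ge1$ and
$f_c=t^{h_c-\hf}+t^{-h_c+\hf}$. Suppose that the symbol at $a+1$ is
$>$. Move all the letters $Z$ inside $c$ to $a+\frac12$ by Lemma
\ref{moves}(1). Lemma \ref{key}, twisted by $\Ber^{a+1}$, gives
$F_aF_{a+1}\nw w\cong f_c\cdot\nw{w'}$. Here $w'$ has single letters
at $a$ and $a+2$, and has $j_c-1$ pairs at $a+1$. If the symbol is
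$<$, the image of Lemma \ref{key} under $\iota$ gives the same
conclusion for $F_{a+1}F_a$.

In either case \eqref{transl} yields
$\chi(\nw w,\mu)=f_c\,\chi(\nw{w'},\mu')$, where $\mu'$ has the cups
of $\mu$ other than $c$. The numbers $h$ and $j$ of these cups have
not changed. So $\Pi(w,\mu)=f_c\,\Pi(w',\mu')$, and the induction is
complete.
\end{proof}

\begin{corollary}
Let the word $w$ of $\lambda$ be alternating and compatible with
$\mu$. Then $L(\mu)$ occurs in $H^*(G/B,\C_\lambda)$ if and only if
every cup $c=(a,b)$ satisfies $\sum_{a\le i\le b}k_i>|c|$ and
$\sigma_a\sigma_b\ne1$. Its total multiplicity is then $2^e$, where
$e$ is the number of cups neither of whose ends is a label
of $\lambda$.
\end{corollary}
\begin{proof}
The criterion is Lemma \ref{support}. As there are no letters $Z$, it
implies $j_c=h_c+k_a+k_b>0$ for all $c$. Now put $t=1$.
\end{proof}

\begin{remark}
For the distinguished Borel subgroup, $w$ is alternating exactly when
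$\lambda$ is regular. Then $d(w)$ is the length of the Weyl group
element making $\lambda$ dominant, and Lemma \ref{commute} places a
dual Kac module in that degree, as in \cite{Zh}.

Other Borel subgroups behave differently. For $s=(1,-1,1,\dots,-1,1)$
the zero weight is singular, with word $X_0(Y_0X_0)^n$. Its
cohomology has only trivial composition factors, and has Poincar\'e
polynomial $\prod_{j=1}^n(1+t^{2j-1})$. For $s=(1,-1,-1,1)$ the zero
weight is regular, with word $X_0Y_0Y_1X_1$. The diagram with crosses
at $\{-1,0\}$ has $\chi=1+t$. Those with crosses at $\{0,1\}$,
$\{-1,1\}$ and $\{-2,-1\}$ have $\chi=t$, and no others occur.
\end{remark}

\subsubsection{The general case}
Let $P$ be arbitrary. Every irreducible $P$-module has the form
\begin{equation}\label{E}
 E=\boxtimes_{a=1}^r\bigl(L(\lambda^a)\otimes
 \Ber^{\sdim(V_1\oplus\dots\oplus V_{a-1})}\bigr)
\end{equation}
for unique weight diagrams $\lambda^a$ of the groups $GL(V_a)$. Then
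$R\Ind_P^G(E)=L(\lambda^1)\circ\dots\circ L(\lambda^r)$.

For diagrams of the same group with the same core, write
$\nu\le\lambda$ if for each $j$ the $j$-th cross of $\nu$ is weakly
to the left of the $j$-th cross of $\lambda$. Put
$D_{\nu\mu}=(-t)^e$ if every cup of $\mu$ has a cross of $\nu$ at
exactly one of its ends, with $e$ of these crosses at right ends. Put
$D_{\nu\mu}=0$ otherwise. This matrix is unitriangular, since
$D_{\nu\nu}=1$ and $D_{\nu\mu}\ne0$ implies $\mu\le\nu$. Let
$(p_{\lambda\nu})$ be its inverse. The $p_{\lambda\nu}$ are the
Kazhdan--Lusztig polynomials of the category of finite dimensional
modules. They are known explicitly and have non-negative coefficients;
see \cite{Br} and \cite[\S5]{BS2}.

Let $\kappa(\nu)$ be the word formed by the $X_i$ for the positions
$i$ marked $>$ in $\nu$, in decreasing order, followed by the $Y_i$
for the positions marked $<$, in increasing order. For a subset $A$
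of the set $\nu^\times$ of crosses of $\nu$, define the plain word
\[
 w(\nu,A)=\kappa(\nu)\prod_{i\in A}Z_{i-\hf}
 \prod_{i\in\nu^\times\setminus A}Z_{i+\hf}.
\]

\begin{theorem}\label{general}
For every parabolic subgroup $P$, every irreducible module \eqref{E}
and every $\mu$, we have
\begin{multline}\label{sum}
 \sum_k[H^k(G/P,E):L(\mu)]\,t^k\\
 =\sum\Bigl(\prod_{a=1}^r p_{\lambda^a\nu^a}\,(-t)^{|A_a|}\,
 t^{-d(w^a)}\Bigr)\chi(w^1\cdots w^r,\mu).
\end{multline}
The sum is over all $\nu^a\le\lambda^a$ and
$A_a\subseteq(\nu^a)^\times$, with $w^a=w(\nu^a,A_a)$, and the last
factor is given by Theorem \ref{main}. A term vanishes if some
$\nu^a$ has a cross to the left of all crosses of $\mu$, so the sum
is finite. The same formula holds for the quantum supergroup.
\end{theorem}
\begin{proof}
The semisimple objects over a fixed group span, under direct sum, the
free $\Z[t^{\pm\hf}]$-module with basis the classes $[L(\mu)]$. In
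this module we claim that
\begin{equation}\label{expand}
 \sum_A(-t)^{|A|}\,[\nw{w(\nu,A)}]=\sum_\mu D_{\nu\mu}[L(\mu)].
\end{equation}
By Proposition \ref{plain}, the coefficient of $[L(\mu)]$ on the left
is $\sum_A(-t)^{|A|}\prod_c[h_c]_t$. Whether a cross $i$ of $\nu$
belongs to $A$ affects $h_c$ only if $i$ is an end of $c$. Hence the
sum factorizes. Let $h$ be the number of crosses of $\nu$ strictly
inside $c$, minus $|c|$. According as $\nu$ has a cross at neither
end of $c$, the left end only, the right end only, or both ends, the
factor of $c$ is
\begin{equation}\label{four}
\begin{gathered}
 {}[h]_t,\qquad [h+1]_t-t[h]_t=t^{-h},\qquad
 [h]_t-t[h+1]_t=-t^{h+1},\\
 (1+t^2)[h+1]_t-t[h]_t-t[h+2]_t=0 .
\end{gathered}
\end{equation}
Working outwards from the innermost cups, we see that the product
vanishes unless each cup has a cross at exactly one end. In that case
every $h$ is zero, and all crosses of $\nu$ are accounted for. This
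proves \eqref{expand}.

Now fix $\mu$ for the group $G$. The function
$(M_1,\dots,M_r)\mapsto\chi(M_1\circ\dots\circ M_r,\mu)$ is
multilinear on the modules just defined. Suppose that $\nu$ has a
cross to the left of all crosses of $\mu$. By Lemma \ref{support},
$L(\mu)$ does not occur in a word containing the letters of some
$w(\nu,A)$. Every irreducible module $L(\nu')$ is a direct summand of
$\nw{w(\nu',\emptyset)}$, since $\Pi(w(\nu',\emptyset),\nu')=1$.
Hence our function vanishes when one of its arguments is $L(\nu)$.

We may therefore discard all such $\nu$, which form a lower set for
$\le$. Only finitely many diagrams $\nu\le\lambda^a$ remain.
Inverting \eqref{expand} on these finite sets and substituting in
each argument gives \eqref{sum}.
\end{proof}

The same proof allows letters $Z_g$ to be inserted among the factors
$L(\lambda^a)$. They are then inserted at the same places in
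$w^1\cdots w^r$. We use this to obtain the analogue of Bott's
vanishing criterion.

\begin{theorem}\label{vanishing}
Let $E$ be the irreducible module \eqref{E}, and let
$\kappa=\kappa(\lambda^1)\cdots\kappa(\lambda^r)$. The following
statements hold for both the classical and the quantum supergroup.
\begin{enumerate}
\item $H^k(G/P,E)=0$ for all $k$ if and only if the word $\kappa$ is
not alternating.
\item If the subscripts in $\kappa$ are distinct, then every
$H^k(G/P,E)$ is semisimple, and is therefore determined by
\eqref{sum}.
\end{enumerate}
\end{theorem}
\begin{proof}
The object $M=R\Ind_P^G(E)$ is a direct summand of a shift of the
word $w(\lambda^1,\emptyset)\cdots w(\lambda^r,\emptyset)$. This word
is zero if $\kappa$ is not alternating. Under the hypothesis of (2)
it is plain. The proof of Proposition \ref{plain} then shows that
$\ell$ has constant parity on the composition factors of each
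$H^k(M)$. This gives (2) by Theorem \ref{known}(4), also in the
quantum case.

Suppose now that $\kappa$ is alternating. Choose a half-integer $g$
to the right of all crosses and core positions of the $\lambda^a$,
and then a large integer $N$. Let $\lambda$ be one of the
$\lambda^a$. We make three observations.

First, $L(\lambda)Z_g$ and $Z_gL(\lambda)$ are isomorphic up to a
shift. Both are semisimple, being summands of shifted plain words. By
\eqref{sum} their polynomials $\chi$ differ by a fixed power of $t$,
because $d(wZ_g)-d(Z_gw)$ is the same for all the words $w=w(\nu,A)$
involved.

Second, let $\varrho$ be the rainbow around $g$ with the core of
$\lambda$ and with $N+|\lambda^\times|$ cups. Then a shift of
$L(\varrho)$ is a summand of the semisimple object $L(\lambda)Z_g^N$.
Indeed, up to a power of $t$,
\[
 \chi(L(\lambda)Z_g^N,\varrho)=\sum_{\nu\le\lambda}p_{\lambda\nu}
 \sum_A(-t)^{|A|}\,\Pi(w(\nu,A)Z_g^N,\varrho).
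\]
The inner sum vanishes unless all crosses of $\nu$ are left ends of
cups of $\varrho$. In that case it factorizes as in \eqref{four},
with $h$ increased by $N$. The cups with a cross contribute powers of
$t$, and the other $N$ cups contribute $[N]_t,\dots,[1]_t$. So all
terms have non-negative coefficients, and for large $N$ the term
$\nu=\lambda$ is non-zero.

Third, a word obtained by inserting sufficiently many letters $Z_g$
into $\kappa$ is non-zero. To see this, apply Lemma \ref{support} to
the compatible rainbow around $g$. No letters lie at the right ends
of its cups. A cup containing all subscripts of $\kappa$ has
$h_c\ge1$. For the other cups $|c|$ is bounded independently of the
number of inserted letters, so again $h_c\ge1$.

By the first two observations, a shift of
$L(\varrho^1)\circ\dots\circ L(\varrho^r)$ is a summand of
$MZ_g^{rN}$, where $\varrho^a$ is the rainbow attached to
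$\lambda^a$. By Corollary \ref{ss}(2), the word
\[
 \prod_{a=1}^r\kappa(\lambda^a)Z_g^{N+|(\lambda^a)^\times|}
\]
is a direct sum of shifts of this same product, and by the third
observation it is non-zero. Hence $MZ_g^{rN}\ne0$, and so $M\ne0$.
\end{proof}

\end{document}
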